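\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\hd}{\dim_{\mathcal H}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\gr}{graph}

\title{Small increments and Hausdorff dimension of some Fourier series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider continuous fractional integrals of modular forms whose typical H\"older exponent $H$ is less than one. At almost every point we determine how rarely a H\"older inequality with a larger exponent holds. We prove that the graphs of their real and imaginary parts have Hausdorff dimension $2-H$ and that the curves they trace in the plane have dimension $\min(2,1/H)$. For Riemann's function these dimensions are $5/4$ and $4/3$.
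\end{abstract}

\maketitle

\section{Introduction}

A continuous function $F:\R\to\R^p$ has pointwise H\"older exponent $H<1$ at $x_0$ if the estimate
\begin{equation}\label{holder}
|F(x)-F(x_0)|=O\big(|x-x_0|^\beta\big)
\end{equation}
holds for $\beta<H$ and fails for $\beta>H$. A single sequence of points is enough to make it fail. A finer description of the irregularity is obtained by measuring the set on which the increments are small.

\begin{definition}
Let $V_F(x_0;h,t)$ be the Lebesgue measure of the set of $x$ in the domain of $F$ such that $|x-x_0|\le h$ and $|F(x)-F(x_0)|\le t$. The \emph{contact exponent} of order $\beta$ of $F$ at $x_0$ is
\[
\kappa(x_0,\beta)=\lim_{h\to0^+}\frac{\log V_F(x_0;h,h^\beta)}{\log h},
\]
when the limit exists.
\end{definition}

Below the H\"older exponent we have $\kappa(x_0,\beta)=1$. Above it, $V_F$ carries geometric information, as the mass distribution principle shows at once:

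\begin{lemma}\label{mass}
Let $A$ be a Borel set of positive measure. If $V_F(x_0;1,t)\le t^{d-o(1)}$ as $t\to0$ for almost every $x_0\in A$, then $\hd F(A)\ge d$. If the same bound holds for $V_F(x_0;t,t)$, then $\hd\gr(F|_A)\ge d$.
\end{lemma}

This information is not contained in the H\"older exponent. There are self-affine functions with exponent $H$ at every point whose graphs have Hausdorff dimension less than $2-H$ (see \cite{PU}).

\medskip

Our subject is the series $f_\alpha(x)=\sum_{n\ge1}a_nn^{-\alpha}e(nx)$, where $e(x)=e^{2\pi ix}$ and $\sum a_ne(nz)$ is a modular form of weight $r$. Put $H=\alpha-r/2$. Chamizo, Petrykiewicz and Ruiz-Cabello \cite[Theorem~3.1]{CPR} proved that for cusp forms the H\"older exponent is $H$ at every irrational point. Pastor \cite{pastor} then found the exponent at every point, for cuspidal and non-cuspidal forms, extending Jaffard's theorem \cite{jaffard} on Riemann's function $\sum n^{-2}\sin(\pi n^2x)$. Box dimensions of graphs were computed in \cite{CC} and \cite{chamizo}. The Hausdorff dimension of Riemann's graph is listed as unknown in \cite{LLZ}. For its complex version, Eceizabarrena \cite{ece} showed that the dimension of the image lies between $1$ and $4/3$. Lai, Lau and Zhang \cite{LLZ} obtained $4/3$ after inserting random phases and conjectured the same value for the original curve.

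Theorem~\ref{main} sharpens \cite[Theorem~3.1]{CPR} and answers these questions for every modular form, in the whole range where $f_\alpha$ is continuous and $H<1$. For $F=\Re f_\alpha$ or $\Im f_\alpha$ it gives
\[
\kappa(x_0,\beta)=1+\beta-H\quad(\beta\ge H,\ \text{almost every }x_0),\qquad \hd\gr F=2-H,
\]
and for the complex series it gives $\hd f_\alpha(\R)=\min(2,1/H)$. For cusp forms it also shows that at \emph{every} irrational point \eqref{holder} with $\beta>H$ can hold only along a set of lower density zero.

The outline of the proof comes from the dimension theory of Weierstrass-type graphs \cite{ledrappier,RS}: a loss of dimension forces distant pieces to overlap, and a gain under convolution excludes this. The closest recent works are those of Liu \cite{liu}, on Weierstrass-type series with real bases, and of Li, Pan, Tong and Xu \cite{LPTX}, on surface repellers whose strong direction depends on the past. The analogue of that dependence in our setting carries a factor $\alpha-1$. It therefore disappears for Riemann's function, which needs a separate argument. Section~\ref{general} deals with self-similar families of functions, Section~\ref{modular} with modular forms, and Section~\ref{examples} with examples.

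\section{General results}\label{general}

Throughout, $p\in\{1,2\}$, $0<H<1$, and logarithms are in base $2$. A dyadic cube of \emph{generation} $l$ is a half-open dyadic subcube of $[0,1)^k$ of side $2^{-l}$. A \emph{cell of level} $u$ is a dyadic cube of $\R^p$ of side $2^{-\lfloor u\rfloor}$. For a random vector $Z$, let $\Ent_u(Z)$ be the entropy of its cell of level $u$. Let $\Ent_{u,m}(Z)\in[0,pm]$ be the entropy of its cell of level $u+m$ given its cell of level $u$. A function on a cube is regarded as a random variable by evaluating it at a uniform point.

Recall that $\Ent_{u,m}$ is concave in the law of $Z$, and that $\Ent_{u,m}(z_0+2^{-u}\lambda Z)=\Ent_{0,m}(Z)+O(1+|\log\lambda|)$. Conditioning on whether $Z$ and $Z'$ are close costs at most one bit, so
\begin{equation}\label{close}
\Ent_{u,m}(Z)\ge\Ent_{u,m}(Z')-pm\Pr\big(|Z-Z'|>2^{-u-m}\big)-O(1).
\end{equation}

We begin with a variant of the local entropy averages of \cite{HS} that applies to sets of exponentially small measure.

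\begin{lemma}\label{averages}
Given $k,M\ge1$ there is $c>0$ with the following property. Let $F:[0,1)^k\to\R^p$ be Borel and $m\ge1$. For each cube $Q$ of generation $l$, let $G_Q:Q\to\R^p$ be constant on the cubes of generation $l+M$, and put for $x\in Q$
\[
w_l(x)=\Ent_{Hl,m}(G_Q)-pm\,\mathbf 1\big\{|F(x)-G_Q(x)|>2^{-Hl-m}\big\}.
\]
Suppose that $A$ lies in a cube $Q_0$ of generation $j\le n$, that $|A|\ge2^{-cn}|Q_0|$, and that $F(A)$ meets $N$ cells of level $Hn$. Then, with $C$ absolute,
\[
(m/H+1)(\log N+pm)\ge\inf_{x\in A}\sum_{l=j}^{n-1}w_l(x)-Cn.
\]
\end{lemma}

\begin{proof}
Let $x$ be uniform on $A$ and $Z=F(x)$. Split each $\Ent_{Hl,m}(Z)$ into $m$ steps of one level. Each step occurs for at most $m/H+1$ values of $l$, so the left side is at least $\sum_{l=j}^{n-1}\Ent_{Hl,m}(Z)$.

Condition on the cube $Q$ of generation $l$ containing $x$. Let $kM-\Delta_Q$ be the conditional entropy of the subcube of generation $l+M$ containing $x$. Then $\Delta_Q\ge0$, with equality only when all subcubes are equally likely. Entropy is continuous on the simplex and the set of subcubes has finitely many partitions. Hence, for some $K=K(k,M)$,
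\[
\Ent_{Hl,m}\big(G_Q(x)\mid x\in Q\big)\ge\Ent_{Hl,m}(G_Q)-1-K\Delta_Q.
\]
By concavity and \eqref{close}, $\Ent_{Hl,m}(Z)$ is at least the mean of $w_l(x)-K\Delta_Q-O(1)$.

Write $kl-\delta_l$ for the entropy of the cube of generation $l$ containing $x$. The mean of $\Delta_Q$ is $\delta_{l+M}-\delta_l$, and $kj\le\delta_l\le-\log|A|\le kj+cn$ for $l\ge j$. These means therefore add up to at most $Mcn$, and we take $c=1/(KM)$.
\end{proof}

Let the increasing affine maps of $\R$ act on the right, measurably and preserving the measure, on a standard probability space $(\Omega,\PP)$. For $I=[x,x+h)$, denote by $\phi_I$ the image of $\phi\in\Omega$ under $t\mapsto x+ht$. We assume that $\phi\mapsto\phi_{[0,1/2)}$ is ergodic.

\begin{definition}
A \emph{self-similar family} of exponent $H$ is a measurable function $X_\phi(t)\in\C$ on $\Omega\times\R$ such that $\EE|X_\phi(1)|<\infty$ and, for each $I=[x,x+h)$ and $t$, almost surely
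\begin{equation}\label{selfsim}
X_{\phi_I}(t)=h^{-H}\big(X_\phi(x+ht)-X_\phi(x)\big).
\end{equation}
\end{definition}

Fix such a family. Laws and entropies of $X_\phi$ refer to the interval $[0,1)$ unless another one is named. Put $T(\phi,x)=(\phi_I,2x\bmod1)$, where $I$ is the half of $[0,1)$ containing $x$. This map preserves the product measure and is ergodic by the random ergodic theorem \cite{kakutani}. Thus for bounded $\Sigma$ and almost every $(\phi,x)$,
\begin{equation}\label{birkhoff}
\sum_{l=j}^{n-1}\Sigma\big(T^l(\phi,x)\big)=(n-j)\EE\Sigma+o(n)\qquad\text{uniformly in }0\le j\le n.
\end{equation}
We say that a property holds \emph{on large sets} if it holds on compact sets $E\subset[0,1)$ of measure arbitrarily close to $1$. By Egorov's theorem, for almost every $\phi$ the convergence in \eqref{birkhoff} is uniform on large sets, for each member of a given countable collection of functions $\Sigma$.

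The letter $P$ will denote a surjective real linear map $\C\to\R^p$. The next result is a Ledrappier--Young formula (cf.\ \cite{FH}).

\begin{proposition}\label{overlap}
There is $d(P)\le\min(p,1/H)$ such that $\EE\Ent_u(PX_\phi)=d(P)u+o(u)$. If $d(P)<1/H$, there are two disjoint compact intervals in $(0,1)$ such that, with positive probability, the laws of $PX_\phi$ on them are not mutually singular.
\end{proposition}

\begin{proof}
Let $x$ be uniform and $Z=PX_\phi(x)$. Let $\chi(\phi)$ be the entropy of the first binary digit of $x$ given $Z$. Let $\chi_{l,n}$ be the entropy of digit $l+1$ given the previous digits and the cell of level $Hn$ of $Z$. By \eqref{selfsim} and the moment condition, the entropy of this cell given the first $n$ digits has bounded expectation. The chain rule yields
\[
\EE\Ent_{Hn}(Z)=n-\sum_{l<n}\EE\chi_{l,n}+O(1).
\]
Again by \eqref{selfsim}, $\chi_{l,n}$ is the average, over the intervals $I$ of generation $l$, of the entropy of the first digit given the position of $PX_{\phi_I}$ in a grid of mesh $O(2^{-H(n-l)})$. For fixed $\phi$, such an entropy tends to $\chi(\phi)$ as the mesh tends to zero, uniformly in the grid. To see this, approximate $\Pr(x<1/2\mid Z)$ in $L^1$ by a uniformly continuous function of $Z$. Since each $\phi_I$ has law $\PP$, it follows that $\EE\chi_{l,n}\to\EE\chi$ as $n-l\to\infty$.

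The first claim follows, with $Hd(P)=1-\EE\chi$. If $d(P)<1/H$, then with positive probability $\chi>0$, so that the laws on the two halves of $[0,1)$ are not mutually singular. Now exhaust the interiors of the halves by compact intervals.
\end{proof}

\begin{proposition}\label{robust}
Let $\Pi$ be a compact set of maps $P$ with $d(P)\ge d$. For almost every $\phi$ the following holds on large sets $E$. Let $\lambda>0$ and $L$ be Lipschitz on $[0,1]$ and put $F=\lambda PX_\phi+L$. Given $\eps>0$ there is $c>0$ such that, for large $n$,
\begin{equation}\label{few}
|E\cap I\cap F^{-1}(U)|\le2^{-cn}|I|
\end{equation}
whenever $P\in\Pi$, $I$ has generation $j\le n$, and $U$ is a union of at most $2^{dH(n-j)-\eps n}$ cells of level $Hn$. Moreover, each such $F$ satisfies at almost every $x$
\begin{equation}\label{frostman}
V_F(x;h,t)\le h\,(th^{-H})^d\,t^{-o(1)}\qquad\text{as }t\to0,\text{ uniformly in }t^{1/H}\le h\le1.
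\end{equation}
\end{proposition}

\begin{proof}
We may assume that $X_\phi$ is bounded on $E$. Take an integer $K\ge1/\eps$ with $K^{-1}\le\lambda\le K$, fix $P_0\in\Pi$, and write $t_M=2^{-M}\lfloor2^Mt\rfloor$. For $Q=[x,x+h)$ we use in Lemma~\ref{averages}
\[
G_Q(x+ht)=F(x)+\lambda(x)h^HP_0X_{\phi_Q}(t_M).
\]
Freezing $\lambda$ and $L$ on $Q\cap E$ produces an error $O(h)=o(h^H)$. Hence, if $\|P-P_0\|\le1/M$ and $l$ is large, we have $w_l\ge\Sigma\circ T^l-O_K(1)$ on $E$, where
\begin{multline*}
\Sigma(\phi,t)=\Ent_{0,m}\big(y\mapsto P_0X_\phi(y_M)\big)\\
-pm\,\mathbf 1\big\{|P_0X_\phi(t)-P_0X_\phi(t_M)|+|X_\phi(t)|/M>2^{-m-1}/K\big\}.
\end{multline*}
By \eqref{selfsim}, $X_\phi(t_M)\to X_\phi(t)$ in probability. So \eqref{close} and Proposition~\ref{overlap} give $\EE\Sigma\ge dm-o(m)$ when $M$ is large in terms of $m$.

Take $m$ large in terms of $K$ and $P_0$. By \eqref{birkhoff} and Lemma~\ref{averages}, for large $n$ the image of any $A\subset E\cap I$ with $|A|\ge2^{-cn}|I|$ meets more than $2^{dH(n-j)-\eps n}$ cells. This is \eqref{few} for $P$ near $P_0$, and finitely many such neighborhoods cover $\Pi$. As $K$ varies, only countably many functions $\Sigma$ are needed.

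Let $A_{j,n}$ be the set of $x\in E$ with $V_F(x;2^{-j},2^{-Hn})>2^{-j-dH(n-j)+2\eps n}$. If $I$ has generation $j$, then $F(A_{j,n}\cap I)$ meets $O(2^{dH(n-j)-2\eps n})$ cells of level $Hn$. Thus $|A_{j,n}|\le2^{-cn}$ for large $n$, and the Borel--Cantelli lemma gives \eqref{frostman}.
\end{proof}

\begin{corollary}\label{cells}
Along a fixed sequence of integers $u\to\infty$, for almost every $(\phi,x)$, the law of $PX_\phi$ gives mass $2^{-(d(P)+o(1))u}$ to the cell of level $u$ containing $PX_\phi(x)$.
\end{corollary}

\begin{proof}
Write this mass as $2^{-uD_u}$. Then $D_u\ge0$ and $\EE D_u\to d(P)$, while $\liminf D_u\ge d(P)$ almost everywhere by \eqref{frostman}. Hence $D_u\to d(P)$ in $L^1$, and we pass to a subsequence.
\end{proof}

Sums of many values have almost full dimension. The use of the central limit theorem for this purpose is due to Hochman \cite{hochman}.

\begin{proposition}\label{sums}
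Assume that almost surely the law of $X_\phi$ is not carried by a line, and fix $P$. For almost every $\phi$ the following holds on large sets $E$. Given $\eps>0$ there are $k$ and $c>0$ such that, for large $n$,
\[
\Big|\Big\{(s_1,\dots,s_k)\in(E\cap I)^k:\ \sum_iPX_\phi(s_i)\in U\Big\}\Big|\le2^{-cn}|I|^k
\]
whenever $I$ has generation $j\le n$ and $U$ is a union of at most $2^{pH(n-j)-\eps n}$ cells of level $Hn$.
\end{proposition}

\begin{proof}
Call a law \emph{$K$-spread} if it dominates $K^{-1}\nu$ for some probability measure $\nu$ on $\{|z|\le K\}$ with covariance at least $K^{-1}\mathrm{Id}$. Given $\eta>0$, choose $K$ such that $PX_\phi$ is $K$-spread with probability at least $1-\eta$.

Let $Z_1,\dots,Z_k$ be independent, with at least half of them $K$-spread. We claim that, for $k$ large in terms of $K$ and $m$,
\begin{equation}\label{clt}
\Ent_{0,m}\Big(k^{-1/2}\sum Z_i\Big)\ge pm-O_K(1).
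\end{equation}
Each spread variable can be drawn from its measure $\nu$ with probability $1/K$. Condition on which variables are drawn in this way and on the values of all the others. With probability at least $1-1/m$, at least $k/(3K)$ variables remain. They are bounded, and their normalized sum has covariance between $(3K^2)^{-1}\mathrm{Id}$ and $K^2\mathrm{Id}$. Its entropy at level $0$ is thus $O_K(1)$. By the Berry--Esseen theorem it gives mass $O_K(2^{-pm})$ to each cell of level $m$. Concavity proves \eqref{clt}.

Let $D_\phi=\{t\in[0,1):|PX_\phi(t)-PX_\phi(t_M)|>2^{-m}/k\}$. Call $(\phi,t)$ bad if $t\in D_\phi$ or $|D_\phi|>1/(km)$. For large $M$ this has probability at most $\eta/k$. Apply Lemma~\ref{averages} to $F=k^{-1/2}\sum PX_\phi(s_i)$, with $G_Q$ given by the values of $F$ at the lower corners of the subcubes. Suppose that no $T^l(\phi,s_i)$ is bad and that at least half of them correspond to $K$-spread laws. Then $w_l\ge pm-O_K(1)$ by \eqref{close} and \eqref{clt}. By \eqref{birkhoff}, at each point of $E^k$ there are at most $3\eta n+o(n)$ other indices $l<n$, and for them $w_l\ge-pm$. The result follows on choosing $\eta$ small and then $K,m,k,M$ in this order.
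\end{proof}

Finally we need a gain under convolution. Write $[\mu]_\sigma$ for the supremum of $|\mu|(B)$ over balls $B$ of radius $\sigma$. For measures on $\R^q$ of total variation at most $1$, smoothing and Plancherel's identity give the standard bounds
\begin{equation}\label{fourier}
\sigma^q\int_{|\xi|\le1/\sigma}|\widehat\mu|^2\ll[\mu]_\sigma,\qquad
[\mu]_\sigma\ll\sigma^q\int_{|\xi|\le1/\sigma}|\widehat\mu|\quad\text{if }\mu\ge0.
\end{equation}

\begin{lemma}\label{gain}
Fix $0\le d<p$, $\eps=(p-d)/4$, $0<c\le\eps/2$ and $k\ge1$, and let $\sigma\to0$. Call a measure on $\R^q$ \emph{flat} if it is a sum $\mu'+\mu''$ of positive measures with $[\mu']_\sigma\ll\sigma^{q-\eps}$ and $\|\mu''\|\le\sigma^c$. Let $\mu_1,\mu_2,\nu$ be positive measures on $\R^p$ of mass at most $1$ with $[\mu_i]_\sigma\le\sigma^{d-o(1)}$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\nu^{*k}$ is flat;
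\item[(b)] $\widehat\nu(\xi)\ll|\xi\cdot v|^{-1/k}$ for a unit vector $v$ and, if $p=2$, the projections of $\mu_1$ and $\mu_2$ on $v^\perp$ are flat.
\end{enumerate}
Then $[\mu_1*\mu_2*\nu]_\sigma\le\sigma^{d+c/k-o(1)}$.
\end{lemma}

\begin{proof}
We estimate $\sigma^p\int_{|\xi|\le1/\sigma}|\widehat\mu_1\widehat\mu_2\widehat\nu|$. By the Cauchy--Schwarz inequality and \eqref{fourier}, the frequencies where $\widehat\nu\ll\sigma^{c/k}$ contribute at most $\sigma^{d+c/k-o(1)}$. Since $p-2\eps=d+2\eps$, it suffices to show that the integral of $|\widehat\mu_1\widehat\mu_2|$ over the other frequencies is $O(\sigma^{-2\eps})$.

In case (a), $|\widehat\nu|^k\le|\widehat{\mu'}|+\sigma^c$ with $\int_{|\xi|\le1/\sigma}|\widehat{\mu'}|^2\ll\sigma^{-\eps}$. The other frequencies therefore form a set of measure $O(\sigma^{-\eps-2c})$.

In case (b) they lie in the strip $|\xi\cdot v|\le\sigma^{-c}$, which settles $p=1$. For $p=2$, lift the decompositions of the projections to $\mu_i=\mu_i'+\mu_i''$. The convolutions involving some $\mu_i''$ give mass at most $\sigma^{c+d-o(1)}$ to each ball, so we may replace $\mu_i$ by $\mu_i'$. On a line $\xi\cdot v=\text{const}$, the function $\widehat{\mu_i'}$ is the Fourier transform of a complex measure on $v^\perp$ dominated by the projection of $\mu_i'$. By \eqref{fourier}, its square integral over the relevant segment is $O(\sigma^{-\eps})$. Integrating across the strip gives $O(\sigma^{-\eps-c})$.
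\end{proof}

\section{Fractional integrals of modular forms}\label{modular}

Let $f(z)=\sum_{n\ge0}a_ne(nz)$ be a nonzero modular form of real weight $r>0$ for a subgroup $\Gamma$ of finite index in $\mathrm{SL}_2(\Z)$, with any multiplier system of modulus one. Put $\alpha_0=r/2$ if $f$ is a cusp form and $\alpha_0=r$ otherwise. Then $f(x+iy)\ll y^{-\alpha_0}$ for $y\le1$. Consequently, for $\alpha>\alpha_0$ the series $f_\alpha$ converges uniformly and is a positive constant multiple of $\int_0^\infty t^{\alpha-1}(f(x+it)-a_0)\,dt$; see \cite{chamizo} and \cite[\S3]{pastor}.

\begin{theorem}\label{main}
Let $\alpha_0<\alpha<r/2+1$ and $H=\alpha-r/2$. Let $F=Pf_\alpha+L$, where $P:\C\to\R^p$ is real linear and surjective and $L$ is locally Lipschitz. Put $d=\min(p,1/H)$.
\begin{enumerate}
\item[(a)] For almost every $x_0$ and all $\beta\ge H$, we have $\kappa(x_0,\beta)=1+d(\beta-H)$.
\item[(b)] For every Borel set $A\subset\R$ of positive measure,
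\[
\hd F(A)=d\qquad\text{and}\qquad\hd\gr(F|_A)=1+d(1-H).
\]
\item[(c)] If $f$ is a cusp form, then for every irrational $x_0$
\[
\lim_{\eta\to0^+}\liminf_{h\to0^+}h^{-1}V_F(x_0;h,\eta h^H)=0.
\]
\end{enumerate}
\end{theorem}

For a cusp form and non-integral $H>1$, the theorem applies to the derivative of order $\lfloor H\rfloor$, which is a multiple of $f_{\alpha-\lfloor H\rfloor}$.

\medskip

We first attach self-similar families to $f$ (cf.\ \cite{CM} for theta sums). Let $j_g(z)$ denote the denominator of $gz$. The operators $\phi\mapsto\zeta j_g(z)^{-r}\phi(gz)$, with $g\in\mathrm{SL}_2(\R)$ and $|\zeta|=1$, form a central extension of $\mathrm{PSL}_2(\R)$ by the circle. It acts on the right on holomorphic functions on the upper half plane $\mathbb H$. Let $\mathcal G_0$ be the subgroup generated by
\[
\phi_{[x,x+h)}(z)=h^{r/2}\phi(x+hz),\qquad\phi^s(z)=(1-sz)^{-r}\phi\Big(\frac z{1-sz}\Big),
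\]
with principal branches. It projects onto $\mathrm{PSL}_2(\R)$, so it is normal. Let $\Gamma^*$ be the group of operators over $\Gamma$ that fix $f$, and let $\mathcal G$ be the closure of $\Gamma^*\mathcal G_0$. Then $\Omega=\Gamma^*\backslash\mathcal G$ has an invariant probability measure $\PP$. We denote a point of $\Omega$ by the corresponding transform $\phi$ of $f$.

The map $\phi\mapsto\phi_{[0,1/2)}$ is ergodic. Indeed, by Mautner's lemma an invariant $L^2$ function is also invariant under the translations and the flow $\phi^s$, which together generate $\mathcal G_0$. Its lift to $\mathcal G$ is then left invariant under the dense subgroup $\Gamma^*\mathcal G_0$, hence constant.

For $r/2<\gamma<r/2+1$ define
\[
X^\gamma_\phi(x)=\int_0^\infty t^{\gamma-1}\big(\phi(x+it)-\phi(it)\big)\,dt,\qquad X_\phi=X_\phi^\alpha.
\]
Thus $X_f$ is a positive multiple of $f_\alpha-f_\alpha(0)$. Each $\phi\in\Omega$ is $O(y^{-\alpha_0})$ on bounded subsets of $\mathbb H$, so $X_\phi$ is almost surely continuous. For other values of $\gamma$ we shall not need continuity.

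\begin{lemma}\label{family}
$X^\gamma$ is a self-similar family of exponent $\gamma-r/2$. Almost surely there is no interval on which the law of $X_\phi^\gamma$ is carried by a line. Moreover, $\EE\sup_{[0,1]}|X_\phi|^q<\infty$ for some $q>1/H$.
\end{lemma}

\begin{proof}
The variable $|\phi(i)|$ is distributed as $y^{r/2}|f(z)|$ under normalized hyperbolic area on $\Gamma\backslash\mathbb H$. For cusp forms it is bounded. Otherwise it lies in $L^q$ for $q<2/r$, and $H>r/2$. In both cases it lies in $L^q$ for some $q>1/H$. By invariance and Cauchy's formula, so does the supremum of $|\phi|$ on any compact set, and $\|\phi^{(N)}(x+iy)\|_q\ll_N y^{-r/2-N}$.

It follows that the integral defining $X^\gamma$ gives an $L^q(\PP)$-valued function $Z$ on $\Im z\ge0$. It is holomorphic in $\mathbb H$ and satisfies $\|Z(z)-Z(w)\|_q\ll|z-w|^{\gamma-r/2}$. A change of variables gives \eqref{selfsim}, and Kolmogorov's continuity criterion gives the last assertion.

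The event that the law on $I$ is carried by a line decreases with $I$, and its probability does not depend on $I$. Almost surely on this event, therefore, $\overline Z=c_1Z+c_2$ almost everywhere on $\R$, with $|c_1|=1$. For $z\in\mathbb H$, Cauchy's formula gives
\[
\int_\R\frac{Z(x)}{(x-z)^2}\,dx=2\pi iZ'(z),\qquad\int_\R\frac{\overline{Z(x)}}{(x-z)^2}\,dx=0.
\]
Hence $Z'\equiv0$ on the event. But for an integer $N>\gamma$ there are nonzero constants $C,C'$ with
\[
\int_0^\infty y^{N-\gamma-1}Z^{(N)}(z+iy)\,dy=C\int_0^\infty t^{N-1}\phi^{(N)}(z+it)\,dt=C'\phi(z).
\]
Since $\phi\ne0$, the event is null.
\end{proof}

Put $\phi^*(z)=(-iz)^{-r}\phi(-1/z)$. A fixed unimodular multiple of $\phi^*$ has law $\PP$, and $(\phi^s)^*(z)=\phi^*(z+s)$. We call a function \emph{tame} at $s\in\R$ if it is $O(y^{-r/2-(1-H)/2})$ in each cone $|x-s|\le Cy$, $y\le2$. By the moment bounds above and the Borel--Cantelli lemma, almost every $\phi^*$ is tame at $0$ and at almost every point.

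The following is a two-variable version of the approximate functional equations of \cite[Lemma~3.8]{CPR} and \cite{pastor}.

\begin{lemma}\label{equation}
Let $\phi\in\Omega$, where either $\phi=f$ or $\phi^*$ is tame at $0$. Suppose that $\phi^*$ is tame at the points of $S\subset[0,1]$, with uniform constants. Put $Y(s)=i\int_0^1t^{r-\alpha}\phi^*(s+it)\,dt$. Then
\begin{equation}\label{twovar}
X_{\phi^s}\Big(\frac u{1+su}\Big)=\frac{X_\phi(u)}{(1+su)^{2H}}+(\alpha-1)\frac u{1+su}\,Y(s)+\mathcal R(u,s),
\end{equation}
with $\mathcal R$ Lipschitz on $[0,1]\times S$. If $\alpha=1$, the left side equals the Riemann--Stieltjes integral $\int_0^u(1+sw)^{-2H}\,dX_\phi(w)$.
\end{lemma}

The central step is the evaluation of the number $d(P)$ for the family $X$.

\begin{proposition}\label{full}
For every $P$ we have $d(P)=\min(p,1/H)$.
\end{proposition}

We deduce the theorem now and prove these two results afterwards.

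\begin{proof}[Proof of Theorem~\ref{main}]
Let $\phi_0=f$; for cusp forms, let $\phi_0$ be any point of $\Omega$. We prove (a) and (b) for $F=PX_{\phi_0}+L$ on $[0,1]$, which suffices by periodicity.

Consider the points $\phi=\zeta(\phi_0^s)_I$ with $0<s<1$, $I\supset[0,1]$ and $\zeta$ a scalar in $\mathcal G$. They form a set of positive measure, so we may choose one having all the almost sure properties used below. In particular $\phi^*$ is tame at $0$, which means that $\phi_0^*$ is tame at $s$. By \eqref{twovar} and \eqref{selfsim}, a bi-Lipschitz change of variable turns $F$ into a restriction of
\[
F_1=\lambda P\zeta^{-1}X_\phi+L_1,
\]
with $\lambda>0$ and $L_1$ Lipschitz on $[0,1]$. It is enough to treat $F_1$. Apply Propositions~\ref{full} and~\ref{robust} with $\Pi=\{P\zeta:|\zeta|=1\}$. Then \eqref{frostman} gives the upper bound for $V_{F_1}$ needed in (a), and Lemma~\ref{mass} gives the lower bounds in (b).

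For the opposite inequalities, let $\omega_I=\osc_IF_1$, with $I$ running over generation $n$. Lemma~\ref{family}, the Borel--Cantelli lemma and H\"older's inequality give
\begin{equation}\label{variation}
\sum_I\omega_I^{q'}\le2^{n(1-q'H)+o(n)}\qquad(0<q'\le q).
\end{equation}
Letting $q'$ decrease to $1/H$, we see that the graph and the image have dimension at most $1/H$. If $p<1/H$, the graph is covered by $O(\sum_I(1+2^n\omega_I)^p)$ cubes of side $2^{-n}$, so its dimension is at most $1+p(1-H)$. This proves (b).

By \eqref{variation}, for almost every $x$ the interval $I\ni x$ satisfies $\omega_I\le|I|^{H-o(1)}$. Hence $V_{F_1}(x;h,h^\beta)\ge h^{\beta/H+o(1)}$, which completes (a) when $d=1/H$. Now let $h=|I|$ and $\omega_I\le h^{H-\eps}$. Then $F_1(I)$ is covered by $O(h^{-p(\beta-H+\eps)})$ sets of diameter $h^\beta$. The points of $I$ where $V_{F_1}(x;h,h^\beta)<h^{1+p(\beta-H)+3\eps}$ therefore have measure $O(h^{1+\eps})$. The Borel--Cantelli lemma completes (a) when $d=p$, first for countably many $\beta$ and then for all $\beta$ by monotonicity.

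For (c), recall that the vertical geodesic ending at an irrational point returns infinitely often to a compact subset of $\Gamma\backslash\mathbb H$. Thus $f_{[x_0-h,x_0+h)}$ tends to some $\phi_0\in\Omega$ along a sequence $h\to0$. All these functions are uniformly $O(y^{-r/2})$. By dominated convergence, $h^{-H}(F(x_0-h+2ht)-F(x_0))$ tends uniformly on $[0,1]$ to a nonzero multiple of $PX_{\phi_0}(t)-PX_{\phi_0}(1/2)$. By (b) for $\phi_0$, the limit vanishes only on a null set. This gives (c).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{equation}]
Put $x=u/(1+su)$. Tameness at $s$ gives $z^{\alpha-1}\phi^s(z)\to0$ as $z\to i\infty$ in vertical strips. By Cauchy's theorem,
\[
X_{\phi^s}(x)=A(u,s)-A(0,s)+i^{-\alpha}\int_i^{i\infty}\big((z-x)^{\alpha-1}-z^{\alpha-1}\big)\phi^s(z)\,dz,
\]
where $A(u,s)=i^{-\alpha}\int_x^i(z-x)^{\alpha-1}\phi^s(z)\,dz$. The substitution $z=w/(1+sw)$ gives
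\begin{equation}\label{A}
A(u,s)=i^{-\alpha}(1+su)^{1-\alpha}\int_u^{i/(1-is)}(w-u)^{\alpha-1}(1+sw)^{r-1-\alpha}\phi(w)\,dw.
\end{equation}
Take a path that begins with the segment $w=u+it$, $0<t\le1$. The rest of the path contributes a smooth function. On the segment, replacing $1+sw$ by $1+su$ produces $(1+su)^{-2H}X_\phi(u)$ plus a Lipschitz function. The error is $\int_0^1t^\alpha k_1(t,u,s)\phi(u+it)\,dt$ with $k_1$ smooth. It is Lipschitz because $\phi'(u+it)\ll t^{-\alpha_0-1}$ and $\alpha>\alpha_0$.

In the integral from $i$ to $i\infty$, put $z=i/t$ and use $\phi^s(i/t)=t^r\phi^*(s+it)$. Together with its factor $i^{-\alpha}$, it becomes
\begin{multline*}
\int_0^1t^{r-\alpha-1}\big((1+ixt)^{\alpha-1}-1\big)\phi^*(s+it)\,dt\\
=(\alpha-1)xY(s)+\int_0^1t^{r-\alpha+1}k_2(t,x)\phi^*(s+it)\,dt,
\end{multline*}
with $k_2$ smooth. For $s,s'\in S$ we have
\[
\phi^*(s+it)-\phi^*(s'+it)\ll|s-s'|\,t^{-r/2-(1-H)/2-1}.
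\]
This follows directly from tameness if $t\le|s-s'|$, and from Cauchy's estimate otherwise. As $t^{-(1+H)/2}$ is integrable, the last integral is Lipschitz, and \eqref{twovar} follows.

If $\alpha=1$, the integral from $i$ to $i\infty$ vanishes, $r-2=-2H$, and $X_\phi$ is the boundary value of a primitive of $i\phi$. The last assertion follows from \eqref{A} on integrating by parts and moving the path to the real axis.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{full}]
Suppose that $d=d(P)<\min(p,1/H)$. We run the argument first for $p=1$. When $p=2$ we may therefore assume that $d(\theta\cdot P)=1$ for all unit vectors $\theta$. Put
\[
W(u,s)=PX_{\phi^s}\big(u/(1+su)\big)\qquad(0\le u,s\le1).
\]
We shall estimate in two incompatible ways how often $W(u,s)$ is close to $W(u',s)$.

\smallskip
\emph{Step 1: the lower bound.}
Enlarge the intervals of Proposition~\ref{overlap} slightly, to disjoint compact intervals $I_0,J_0\subset(0,1)$. Let $\mu_s,\mu_s'$ be the images under $W(\cdot,s)$ of Lebesgue measure on $I_0$ and $J_0$. The flow $\phi^s$ preserves $\PP$. By Fubini's theorem, applied to small values of $s$, we can fix $\phi$ such that
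\[
4\delta:=\int_0^1\|\mu_s\wedge\mu_s'\|\,ds>0,
\]
and such that $\phi$, $\phi^*$ and almost every $\phi^s$ have the almost sure properties established above. The function $Y$ differs from $iX^{r+1-\alpha}_{\phi^*}$ by a Lipschitz function, so we may replace it by the latter in \eqref{twovar}. It is then a typical member of a self-similar family of exponent $1-H$.

The theorems of Egorov and Lebesgue provide sets $E,S\subset[0,1)$ and compact sets $G\subset G_0\subset E\times S$, with $|G|>1-\delta$, for which the following hold uniformly.
\begin{enumerate}
\item[(i)] $PX_\phi$ satisfies \eqref{frostman} on $E$, and $\osc_IX_\phi\le|I|^{H-o(1)}$ for dyadic $I$ meeting $E$. If $p=2$, the functions $\theta\cdot PX_\phi$ satisfy \eqref{few} with $1$ in place of $d$.
\item[(ii)] Lemma~\ref{equation} applies to $S$, Proposition~\ref{sums} holds for $PY$ on $S$, and $\osc_{B\cap S}Y\le|B|^{1-H-o(1)}$ for dyadic $B$.
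\item[(iii)] $V_{W(\cdot,s)}(u;1,t)\le t^{d-o(1)}$ for $(u,s)\in G_0$.
\item[(iv)] If $(u,s)\in G$ and $B\ni s$ is a sufficiently short dyadic interval, then $(u,s')\in G_0$ for at least half of the points $s'\in B$.
\end{enumerate}
For the last part of (ii), compare $Y(s)$ with the value at the left endpoint of $B$, and use the first moment and the Borel--Cantelli lemma.

Let $N(\rho)$ be the measure of the set of $(u,u',s)\in I_0\times J_0\times[0,1]$ with
\[
(u,s),(u',s)\in G\qquad\text{and}\qquad|W(u,s)-W(u',s)|\le\rho.
\]
Fix $\eta>0$. By Corollary~\ref{cells} there are arbitrarily small $\rho$ with the following property: after a set of pairs $(u,s)$ of measure $\delta$ is removed, each $W(\cdot,s)$ takes its values in at most $\rho^{-d-\eta}$ cells of side $\rho/2$. Remove also the complement of $G$. What remains of $\mu_s$ and $\mu_s'$ has a common part of mean mass at least $2\delta$. The Cauchy--Schwarz inequality gives, for these $\rho$,
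\begin{equation}\label{lower}
N(\rho)\ge4\delta^2\rho^{d+\eta}.
\end{equation}

\smallskip
\emph{Step 2: decomposition into boxes.}
A constant $\tau>0$ will be chosen below. For small $\rho$, take a dyadic length $a$ such that $\rho_0=a^H$ satisfies $\rho_0^{1+\tau}\asymp\rho$, and put $\sigma=\rho_0^\tau$. Let $I,J$ be dyadic intervals of length $a$ containing points $u_I\in E\cap I_0$ and $u_J\in E\cap J_0$. For each such pair we shall partition $[0,1)$ into dyadic intervals $B$ of length $O(\sigma)$ so that, on $I\times J\times(B\cap S)$,
\begin{equation}\label{frozen}
\begin{gathered}
W(u,s)-W(u',s)=\lambda_1PX_\phi(u)-\lambda_2PX_\phi(u')+\Phi(s)+z_0+O(\rho),\\
\osc_{B\cap S}\Phi\le\rho_0^{1-o(1)}.
\end{gathered}
\end{equation}
The constants $\lambda_i\in[1/4,1]$ and $z_0$, and the function $\Phi$, may depend on the box $I\times J\times B$.

Restrict the uniform probability measures of $I,J,B$ to $E,E,S$, respectively. Let $\mu_1,\mu_2,\nu$ be their images under $\lambda_1PX_\phi/\rho_0$, $-\lambda_2PX_\phi/\rho_0$ and $\Phi/\rho_0$. By (i), $[\mu_i]_\sigma\le\sigma^{d-o(1)}$. We now construct the partition and check the remaining hypothesis of Lemma~\ref{gain}, with constants independent of the box.

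\smallskip
\emph{The case $\alpha\ne1$.} Take $1+\tau=\min(1/H,1/(1-H))$, and let all the intervals $B$ have a length $b$ with $b^{1-H}\asymp\rho_0$. Freezing the smooth coefficients and $\mathcal R$ in \eqref{twovar} costs $O(a+b)=O(\rho)$. This gives \eqref{frozen} with $\Phi=\lambda_3PY$. Here $|\lambda_3|\asymp1$, because $\alpha\ne1$ and $I_0,J_0$ are disjoint.

With $\eps$ as in Lemma~\ref{gain}, at most $\sigma^{-p+\eps}$ cubes of a grid of mesh $\sigma$ can have $\nu^{*k}$-mass greater than $\sigma^{p-\eps}$. Apply Proposition~\ref{sums} to $B$, with $n$ defined by $2^{-(1-H)n}\asymp\rho$, and note that $n\asymp\log(1/\sigma)$. It provides $k$ and $c>0$ such that these cubes have total mass at most $\sigma^c$. Thus (a) holds.

\smallskip
\emph{The case $\alpha=1$.} The functions
\[
g(s)=\theta\cdot P\int_{u'}^u(1+sw)^{-2H}\,dX_\phi(w)\qquad(u\in I_0,\ u'\in J_0,\ |\theta|=1)
\]
form a compact family of holomorphic functions on $\Re s>-1$. None has $g''\equiv0$. Otherwise all the moments of order at least $2$ of $d(\theta\cdot PX_\phi)$ between $u'$ and $u$ would vanish, and $\theta\cdot PX_\phi$ would be constant there, contrary to Lemma~\ref{family}.

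By Hurwitz's theorem and compactness, there is $k$ such that each $g''$ has fewer than $k$ zeros in $[0,1]$, and $|g'|\asymp|R|$ on $[0,1]$ for some monic polynomial $R$ of degree less than $k$. The constants are uniform in $g$. Elementary estimates for polynomials of bounded degree now show that, for every dyadic interval $B$,
\[
\osc_Bg\asymp|B|\sup_B|g'|\gg|B|^k.
\]
They also show that the oscillations on $B$ and on its parent are comparable, and that $|g'|\le\eta\sup_B|g'|$ only on a proportion $O(\eta^{1/k})$ of $B$. Integrating by parts on the rest of $B$, with $\eta=(y\osc_Bg)^{-1/2}$, we obtain
\begin{equation}\label{vdc}
\frac1{|B|}\int_Be^{iyg(s)}\,ds\ll(y\osc_Bg)^{-1/(2k)}\qquad(y>0).
\end{equation}

Take $\Phi(s)=P\int_{u_J}^{u_I}(1+sw)^{-2H}dX_\phi(w)$ and $\tau=1/(2k)$. Let $B$ run over the maximal dyadic intervals with $\osc_B\Phi\le\rho_0$. Then $\osc_B\Phi\asymp\rho_0$ and $|B|\ll\rho_0^{1/k}$. In the integrals from $u_I$ to $u$ and from $u_J$ to $u'$, freezing the kernel costs $(a+|B|)\rho_0^{1-o(1)}=O(\rho)$. This gives \eqref{frozen}.

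Let $v$ be the direction of a chord of $\Phi(B)$ of length $\asymp\rho_0$. Then $\osc_B(\xi\cdot\Phi/\rho_0)\gg|\xi\cdot v|$. Enlarge $\nu$ by dropping the restriction to $S$. By \eqref{vdc}, $\widehat\nu(\xi)\ll|\xi\cdot v|^{-1/(2k)}$. If $p=2$, the projection of $\mu_i$ on $v^\perp$ gives mass greater than $\sigma^{1-\eps}$ to at most $\sigma^{-1+\eps}$ intervals of a grid of mesh $\sigma$. By the last part of (i), which is uniform in the direction, their total mass is at most $\sigma^c$. Thus (b) holds.

\smallskip
In both cases Lemma~\ref{gain} gives $c_1>0$ such that, for small $\rho$, each box contributes at most $\sigma^{d+c_1}a^2|B|$ to $N(\rho)$.

\smallskip
\emph{Step 3: counting the boxes.}
Call a box \emph{active} if it contains a point counted in $N(\rho)$. By \eqref{frozen} and (i), an active box satisfies $|W(u,s)-W(u',s)|\le\rho_0^{1-o(1)}$ on the whole of $I\times J\times(B\cap S)$.

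Let $S_I$ be the set of $s$ such that $(u,s)\in G_0$ for some $u\in I$. By (iv), $|B|\le2|B\cap S_I|$ for every active box. Fix $I$ and $s\in S_I$, and apply (iii) at such a point $(u,s)$. It shows that the intervals $J$ for which some box $I\times J\times B$ with $B\ni s$ is active have total length at most $\rho_0^{d-o(1)}$. Integrating in $s$ and summing over $I$, we find that the active boxes have total volume at most $\rho_0^{d-o(1)}$. Therefore
\[
N(\rho)\le\rho_0^{d-o(1)}\sigma^{d+c_1}\le\rho^{d+c_2}
\]
for some $c_2>0$ and all small $\rho$. This contradicts \eqref{lower} when $\eta<c_2$.
\end{proof}

\section{Examples}\label{examples}

The theta function $\sum_{n\in\Z}e(n^2z)$ has weight $1/2$ for $\Gamma_0(4)$. Taking $\alpha=b/2$, Theorem~\ref{main} applies to
\[
R_b(x)=\sum_{n=1}^\infty\frac{e(n^2x)}{n^b}\qquad(1<b<5/2),
\]
with $H=(2b-1)/4$. We obtain
\[
\hd\gr\Re R_b=\hd\gr\Im R_b=\frac94-\frac b2,\qquad\hd R_b(\R)=\min\Big(2,\frac4{2b-1}\Big).
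\]
In particular, the graph of Riemann's function has Hausdorff dimension $5/4$ over every interval. The curve studied in \cite{ece}, which models the motion of a corner of a polygonal vortex filament, is
\[
t\longmapsto-\frac1{2\pi^2}R_2(-2\pi t)+it+\frac1{12}.
\]
Its linear part is absorbed in $L$, so its image has dimension $4/3$, as conjectured in \cite{LLZ}.

\medskip

Let $a_n$ be the coefficients of the cusp form of weight $2$ attached to an elliptic curve over the rationals. For $1<\alpha<2$, the graph of $\sum a_nn^{-\alpha}\sin(2\pi nx)$ has Hausdorff dimension $3-\alpha$. The first plot in \cite[\S4]{CPR} corresponds to $\alpha=7/4$, so it represents a set of dimension $5/4$. At almost every $x_0$, the points within distance $h$ at which the increment is at most $h$ fill a proportion $h^{1/4+o(1)}$ of the interval.

\medskip

For Ramanujan's $\Delta$ and $6<\alpha\le13/2$, the curve $\sum\tau(n)n^{-\alpha}e(nx)$ has dimension $2$. The argument does not decide whether it has positive area when $\alpha<13/2$. Nor does it decide whether the distribution of $\Re f_\alpha$ is absolutely continuous, since \eqref{frostman} loses a factor $t^{-o(1)}$.

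\end{document}
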